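\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, linkcolor=red, citecolor=blue]{hyperref}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\Gap}{\mathsf{Gap}}
\newcommand{\Disc}{\mathsf{Disc}}
\newcommand{\MC}{\mathsf{MC}_3}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\bits}{\{0,1\}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Complexity of preparing AKLT states on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
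We study the cost of preparing the Affleck--Kennedy--Lieb--Tasaki (AKLT) state of a finite graph on a quantum computer. We prove that on every bipartite graph it can be prepared to trace distance $\epsilon$ in time polynomial in the number of edges and in $\log(1/\epsilon)$. No spectral gap or decay of correlations is assumed, so the result covers the honeycomb and square lattices as well as the cubic lattice, where N\'eel order is expected. On the same graphs, the norm and the correlation functions of the state can be approximated classically in polynomial time. Bipartiteness cannot be dropped: on general graphs of bounded degree, two-point functions are $\mathsf{NP}$-hard to estimate, and efficient preparation would imply $\mathsf{NP}\subseteq\mathsf{BQP}$. We also construct bounded-degree graphs on which the AKLT Hamiltonian has an exponentially small gap.
\end{abstract}

\maketitle

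\section{Introduction}

The valence-bond-solid states of Affleck, Kennedy, Lieb and Tasaki~\cite{AKLT} are among the best known exact ground states of quantum antiferromagnets, and they are the prototypes of tensor network states. Let $G=(V,E)$ be a finite graph with no self-loops or isolated vertices, possibly with parallel edges, and let $d_v$ be the degree of $v$. Place a qubit on each of the $n=2|E|$ half-edges. The AKLT state of $G$ is
\begin{align}\label{eq:aklt}
\psi_G=\frac{\Pi\Phi}{\|\Pi\Phi\|}\,,\qquad\text{where}\qquad \Phi=\bigotimes_{e\in E}\big(\ket{01}-\ket{10}\big)\,,\qquad \Pi=\bigotimes_{v\in V}\Pi_v\,,
\end{align}
and $\Pi_v$ projects the $d_v$ qubits at $v$ onto their symmetric subspace, which carries spin $d_v/2$. The orientations of the edges affect only the overall sign.

A basic question is whether $\psi_G$ can be prepared efficiently. Part of its interest comes from the fact that on the honeycomb lattice $\psi_G$ is a universal resource for measurement-based quantum computation~\cite{Miyake,WAR}. The short description~\eqref{eq:aklt} does not answer the question. Postselecting on $\Pi$ typically succeeds with exponentially small probability, and preparing general tensor network states is as hard as postselected quantum computation~\cite{SWVC}. For chains, efficient methods are well known~\cite{Schoen,Smith}.

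In two and more dimensions, work on the problem has mostly followed one of two routes:
\begin{enumerate}[(a)]
\item move from a simple state to $\psi_G$ through the ground states of a sequence of local Hamiltonians;
\item build the state from small pieces by measurements, correcting or discarding unwanted outcomes.
\end{enumerate}
The guarantees for route (a) require a lower bound on the spectral gap of every Hamiltonian in the sequence~\cite{GMC,STV}. On the honeycomb lattice the final Hamiltonian is gapped~\cite{LSW,PW}, and numerics indicate that an adiabatic scheme is efficient~\cite{WMC}. On the cubic lattice, simulations show N\'eel order~\cite{PSA}, so a uniform gap is not expected. On route (b), the probabilistic schemes of~\cite{MCF} need exponentially many repetitions, and the correction of unwanted outcomes is obstructed by the cycles of $G$. Guo, Litvinov, Wei, Khan and Smith~\cite{Guo} call this the loop problem. They leave it unresolved, and prepare AKLT states of modified lattices instead.

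Another line of work uses zeros of generating polynomials. Wong, Bravyi, Gosset and Liu~\cite{WBGL} showed that states whose Lee--Yang radius is a constant larger than one have circuits of quasi-polynomial size. After a spin flip on one sublattice, a bipartite AKLT state has radius exactly one, so their theorem does not apply. Their subsequent polynomial-time algorithm~\cite{BGLW} concerns Heisenberg-type Hamiltonians. To our knowledge, no polynomial-time preparation of $\psi_G$ was known on the cubic lattice, or on general bipartite graphs.

We show that cycles of even length are never an obstruction, while cycles of odd length can be:
\begin{itemize}
\item If $G$ is bipartite, then $\psi_G$ can be prepared in polynomial time, whatever its degrees and geometry.
\item On general graphs, even of bounded degree, it cannot, unless $\mathsf{NP}\subseteq\mathsf{BQP}$.
\end{itemize}

\subsection{Main Results}

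Our quantum algorithms are uniform, use a fixed finite universal gate set, and may use measurements and classical random bits.

\begin{definition}
An algorithm prepares $\psi_G$ to accuracy $\epsilon$ if its output is an $n$-qubit state $\rho$ with $\frac12\big\|\rho-\ket{\psi_G}\bra{\psi_G}\big\|_1\le\epsilon$.
\end{definition}

\begin{theorem}\label{thm:quantum}
There are constants $\Delta<\infty$ and $\epsilon_0>0$ for which the following hold.
\begin{enumerate}
\item There is a quantum algorithm which, given a bipartite graph $G$ and $\epsilon\in(0,\frac12)$, prepares $\psi_G$ to accuracy $\epsilon$ in time polynomial in $n$ and $\log(1/\epsilon)$.
\item If a polynomial-time quantum algorithm prepares $\psi_G$ to accuracy $\epsilon_0$ for every simple graph $G$ of maximum degree at most $\Delta$, then $\mathsf{NP}\subseteq\mathsf{BQP}$.
\end{enumerate}
\end{theorem}

Item (1) includes boxes and even tori in $\mathbb Z^d$ for every $d$. Since parallel edges are allowed, it also includes the higher-spin states of~\cite{AAH}, which have several singlets on each bond.

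The same division appears for classical computation. Let $\mathbf S_v=(S_v^1,S_v^2,S_v^3)$ be the spin operators at $v$. Recall that an FPRAS for a nonnegative quantity is a randomized algorithm which runs in time polynomial in the input size and $1/\gamma$, and which with probability at least $3/4$ returns the quantity up to a factor in $[e^{-\gamma},e^{\gamma}]$.

\begin{theorem}\label{thm:classical}
There are constants $\Delta<\infty$ and $\eta>0$ for which the following hold.
\begin{enumerate}
\item For bipartite $G$ there is an FPRAS for $\|\Pi\Phi\|^2$. Moreover, in time polynomial in $n$ and $1/\epsilon$, a classical randomized algorithm can
\begin{itemize}
\item sample from the distribution $|\psi_G(x)|^2$ on $\bits^n$ to total-variation distance $\epsilon$;
\item estimate $\langle\psi_G,O\psi_G\rangle$ to within $\epsilon$ with probability at least $3/4$, where $O$ is a Pauli string of any length, or a given Hermitian matrix of norm at most one on $O(\log n)$ qubits.
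\end{itemize}
\item Given a simple graph $G$ of maximum degree at most $\Delta$ and vertices $u,v$, it is $\mathsf{NP}$-hard under Turing reductions to estimate $\langle\psi_G,\mathbf S_u\cdot\mathbf S_v\,\psi_G\rangle$ to within $\eta$.
\end{enumerate}
\end{theorem}

Our last result is an unconditional obstruction to route (a). For a simple graph, the AKLT Hamiltonian acts on the range of $\Pi$ by
\[
H_G=\sum_{e=uv\in E}P_e\,,
\]
where $P_e$ projects the spins at $u$ and $v$ onto total spin $(d_u+d_v)/2$. It is nonnegative, and $\psi_G$ spans its kernel~\cite{KLT}. Let $\Gap(G)$ be its second smallest eigenvalue.

\begin{theorem}\label{thm:gap}
There are constants $\Delta<\infty$ and $c>0$, and arbitrarily large connected simple graphs $G=(V,E)$ of maximum degree at most $\Delta$, such that $\Gap(G)\le e^{-c|V|}$.
\end{theorem}

\begin{remark}
We use two recent results as black boxes. The algorithms rely on the FPRAS for mixed discriminants of Chen and Liu~\cite{ChenLiu}, stated as Theorem~\ref{thm:chen-liu}. It comes from their work on counting common bases of two matroids, a problem for which an FPRAS was given shortly before in~\cite{OpenAI}. The hardness results rely on a theorem of Piddock~\cite{Piddock}, stated as Theorem~\ref{thm:piddock}. Theorem~\ref{thm:gap} uses neither.
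\end{remark}

\begin{remark}
We have not optimized the running times, and the algorithms are not meant to be practical. We prove no lower bound on $\Gap(G)$ for bipartite graphs. The negative results are worst-case statements, and do not concern particular non-bipartite lattices such as the triangular lattice.
\end{remark}

\subsection{Outline and proof ideas}

Section~\ref{sec:prelim} collects the representations of $\psi_G$ that we need. The rest of the paper proceeds as follows.

\subsubsection{Preparation on bipartite graphs}
After a sign change on one sublattice, $\Pi\Phi$ becomes a vector $\Psi$ with nonnegative entries. Each entry is an exponentially long sum $\Psi(x)=\sum_y w(x,y)$ of explicit terms. There are then two steps.
\begin{enumerate}
\item We show that the marginals of $\Psi(x)^2$ are mixed discriminants. The projector $\Pi_v$ factors into lazy swaps, and the six nonzero entries of a lazy swap are the weighted squared minors of a $2\times4$ matrix. Gluing these matrices along the wires of the circuit $\Pi\cdot\Pi$ gives a single mixed discriminant.
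\item We use approximate marginals only to define a proposal distribution for the pair $(x,y)$. We prepare the proposal in superposition, multiply by an exactly computable importance weight, and then undo the preparation of $y$. The counting errors cancel identically, and with probability at least $1/5$ what remains is $\Psi/\|\Psi\|$.
\end{enumerate}
The link between approximate counting and state preparation goes back to~\cite{ATS,GR}. Used directly, it would give a running time polynomial in $1/\epsilon$. Step (2) reduces this to a polynomial in $\log(1/\epsilon)$. It is a coherent form of the rejection step of~\cite{JVV}, built from quantum rejection sampling~\cite{ORR} and the prepare--unprepare construction used for linear combinations of unitaries~\cite{CW}. Both steps are carried out in Section~\ref{sec:bipartite}.

\subsubsection{Hardness on general graphs}
In spin coherent states, $|\psi_G|^2$ is the Gibbs measure of a classical antiferromagnet of unit vectors~\cite{AAH}. Replacing every edge by many paths of odd length lowers its effective temperature while keeping the degrees bounded. Its correlations then determine the optimum of a hard vector max-cut problem; see Section~\ref{sec:hardness}.

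\subsubsection{The exponentially small gap}
By combining paths of even and odd length, we make the classical spins select an orthonormal frame. The two orientations of the frame are exchanged by $\sigma\mapsto-\sigma$ and separated by a bottleneck. In Section~\ref{sec:gap} we turn this bottleneck into a quantum state of low energy.

\section{Some Preliminary Representations of the AKLT State}\label{sec:prelim}

\subsection{Removing the signs}
Suppose $G$ is bipartite with parts $V_+$ and $V_-$, and list the $V_+$ qubit of each edge first. For $x\in\bits^n$, let $|x_v|$ be the number of ones among the qubits at $v$. Define
\[
D\ket x=\prod_{v\in V_+}(-1)^{|x_v|}\,\ket x\,,\qquad \Phi^+=\bigotimes_{e\in E}\big(\ket{01}+\ket{10}\big)\,,\qquad \Psi=\Pi\Phi^+\,.
\]
The operator $D$ is a product of single-qubit Pauli gates. It commutes with $\Pi$ and maps $\Phi^+$ to $\Phi$. Therefore
\begin{align}\label{eq:signs}
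\psi_G=D\Psi/\|\Psi\|\qquad\text{and}\qquad\|\Pi\Phi\|=\|\Psi\|\,.
\end{align}
Since $\Pi_v$ is the average of all permutations of the qubits at $v$,
\begin{align}\label{eq:w}
\Psi(x)=\sum_{y\in\bits^n}w(x,y)\,,\qquad w(x,y):=\bra x\Pi\ket y\,\Phi^+(y)=\Phi^+(y)\prod_{v\in V}\frac{\mathbf 1\{|x_v|=|y_v|\}}{\binom{d_v}{|x_v|}}\,.
\end{align}
In particular $w$ is nonnegative, rational, and computable in polynomial time.

\subsection{Factoring the symmetrizer}
A \emph{lazy swap} is a two-qubit operator $T_p=(1-p)I+p\,\mathrm{SWAP}$ with $p\in(0,1)$. The following fact is well known; see~\cite{AH} for much more.

\begin{lemma}\label{lem:lazy}
The symmetrizer $\Pi^{(d)}$ on $d$ qubits is a product of $\binom d2$ lazy swaps. Precisely, $\Pi^{(1)}=I$ and
\[
\Pi^{(d)}=\big(\Pi^{(d-1)}\otimes I\big)\,T_{(d-1)/d}^{(d-1,d)}\cdots T_{2/3}^{(2,3)}\,T_{1/2}^{(1,2)}\,,
\]
where the superscripts on $T$ name the qubits acted on.
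\end{lemma}

\begin{proof}
The right-hand side is the expectation of a random permutation of $d$ items. By induction on $j$, after the lazy swap on $(j-1,j)$ the item in position $j$ is uniform among the first $j$ items. Hence the item that ends in position $d$ is uniform. The factor $\Pi^{(d-1)}$ puts the remaining items in an independent uniform order, so the whole permutation is uniform.
\end{proof}

\subsection{Coherent states}
Now let $G$ be arbitrary. Write $d\sigma$ for the uniform probability measure on $\Sph$, or on a product of copies of $\Sph$. For $\sigma\in\Sph$, let $\ket\sigma$ be a qubit state with Bloch vector $\sigma$, with the phase chosen measurably. Define $W_v$ from the range of $\Pi_v$ to $L^2(\Sph)$ by
\[
(W_v\phi)(\sigma)=\sqrt{d_v+1}\;\bra{\sigma}^{\otimes d_v}\phi\,.
\]
We use the standard identities (see~\cite{Lieb})
\begin{align}\label{eq:coherent}
W_v^*W_v=I\qquad\text{and}\qquad S_v^j=\big(\tfrac{d_v}2+1\big)\,W_v^*\sigma^jW_v\,,\quad j=1,2,3\,,
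\end{align}
where $\sigma^j$ acts by multiplication. Thus $W=\bigotimes_vW_v$ is an isometry. The next lemma is due to Arovas, Auerbach and Haldane~\cite{AAH}.

\begin{lemma}\label{lem:classical}
The vector $\Pi\Phi$ is nonzero, and the probability measure $\mu_G(d\sigma):=|W\psi_G(\sigma)|^2d\sigma$ on $(\Sph)^V$ satisfies
\[
\mu_G(d\sigma)\propto\prod_{uv\in E}(1-\sigma_u\cdot\sigma_v)\,d\sigma\,.
\]
For $u\ne v$,
\[
\langle\psi_G,\mathbf S_u\cdot\mathbf S_v\,\psi_G\rangle=\big(\tfrac{d_u}2+1\big)\big(\tfrac{d_v}2+1\big)\,\mu_G(\sigma_u\cdot\sigma_v)\,.
\]
\end{lemma}

\begin{proof}
The vector $\bigotimes_v\ket{\sigma_v}^{\otimes d_v}$ is fixed by $\Pi$, so its overlap with $\Pi\Phi$ equals its overlap with $\Phi$. The latter is a product over the edges $uv$ of factors of squared modulus $(1-\sigma_u\cdot\sigma_v)/2$. This proves the first two claims. The last follows from~\eqref{eq:coherent}, since $W$ is a tensor product.
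\end{proof}

\begin{lemma}\label{lem:path}
For $\ell\ge1$ and $\sigma_0,\sigma_\ell\in\Sph$,
\[
\int\prod_{i=1}^{\ell}(1-\sigma_{i-1}\cdot\sigma_i)\,d\sigma_1\cdots d\sigma_{\ell-1}=1+(-1)^\ell\,3^{1-\ell}\,\sigma_0\cdot\sigma_\ell\,.
\]
\end{lemma}

\begin{proof}
Use induction and the identity $\int(1+t\,a\cdot\sigma)(1-\sigma\cdot b)\,d\sigma=1-\frac t3\,a\cdot b$.
\end{proof}

\section{Polynomial-time preparation on bipartite graphs}\label{sec:bipartite}

In this section $G$ is bipartite, and we prove item (1) of Theorems~\ref{thm:quantum} and~\ref{thm:classical}. For a binary string $\tau$ of length at most $2n$, define
\begin{align}\label{eq:Z}
Z(\tau)=\sum_{\substack{x,y\in\bits^n\\ xy\text{ begins with }\tau}}\Psi(x)\,w(x,y)\,,
\end{align}
where $xy$ denotes concatenation. By~\eqref{eq:w}, for $x,y\in\bits^n$,
\begin{align}\label{eq:Z-values}
Z(\emptyset)=\|\Psi\|^2\,,\qquad Z(x)=\Psi(x)^2\,,\qquad Z(xy)=\Psi(x)\,w(x,y)\,.
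\end{align}

\subsection{The marginals are mixed discriminants}
For $m\times m$ matrices $A_1,\dots,A_m$, let $\Disc(A_1,\dots,A_m)$ be the coefficient of $t_1\cdots t_m$ in $\det(\sum_it_iA_i)$. Some authors divide this by $m!$, which makes no difference below.

\begin{theorem}[{\cite[Corollary C.13]{ChenLiu}}]\label{thm:chen-liu}
There is an FPRAS for $\Disc(A_1,\dots,A_m)$ when $A_1,\dots,A_m$ are rational positive semidefinite $m\times m$ matrices.
\end{theorem}

\begin{proposition}\label{prop:disc}
Given $G$ and $\tau$, one can compute in polynomial time an integer $m\le2n^2$, a rational $C>0$, and rational positive semidefinite $m\times m$ matrices $A_1,\dots,A_m$ such that
\[
\Disc(A_1,\dots,A_m)=C\,Z(\tau)\,.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a network for $Z(\tau)$.}
Expand both copies of $\Pi$ in $\bra{\Phi^+}\Pi\cdot\Pi\ket{\Phi^+}$ using Lemma~\ref{lem:lazy}. This gives a directed network with three kinds of nodes:
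\begin{itemize}
\item $|E|$ \emph{sources}, the factors of $\ket{\Phi^+}$, each with two outgoing wires;
\item $g=2\sum_v\binom{d_v}2$ \emph{gates}, the lazy swaps, each with two incoming and two outgoing wires;
\item $|E|$ \emph{sinks}, the factors of $\bra{\Phi^+}$, each with two incoming wires.
\end{itemize}
Each wire has a \emph{tail} at the node it leaves and a \emph{head} at the node it enters. Counting tails shows that the number of wires is $m=2|E|+2g\le 2n^2$.

For an assignment $z\in\bits^m$ of bits to the wires, let $\mathrm{val}(z)$ be the product of the following node values. A gate contributes the matrix entry of its $T_p$. A source or sink contributes $1$ if its two bits differ, and $0$ otherwise. Suppose we fix the bits on the $n$ wires leaving the sources to be $y$, and the bits on the $n$ wires between the two copies of $\Pi$ to be $x$. Summing $\mathrm{val}(z)$ over the remaining bits gives
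\[
\bra{\Phi^+}\Pi\ket x\,\bra x\Pi\ket y\,\Phi^+(y)=\Psi(x)\,w(x,y)\,.
\]
Hence $Z(\tau)$ is the sum of $\mathrm{val}(z)$ over all $z$ satisfying a list of constraints, each of which prescribes the bit on one wire. At a vertex of degree one a wire may be constrained twice, which causes no difficulty.

\emph{Step 2: node values as squared determinants.}
Say that $z$ \emph{selects} the tail of wire $i$ if $z_i=1$, and its head if $z_i=0$. Give each source and sink a copy of $\mathbb Q$, and each gate a copy of $\mathbb Q^2$. The value of a node vanishes unless the number of selected ends at the node equals the dimension of its space. For sources and sinks this is the definition. For a gate it holds because $T_p$ conserves the number of ones.

We attach to each end a weight and a vector in the space of its node. At a source or sink, both ends get the weight $1$ and the vector $1$. Consider a gate $T_p$ with incoming ends $a,b$ and corresponding outgoing ends $a',b'$. Put $c_p=p(1-p)$ and use
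\[
\begin{array}{c|cccc}
\text{end}&a&b&a'&b'\\ \hline
\text{vector}&(1,0)&(0,1)&(1,1)&(-p,\,1-p)\\
\text{weight}&p&1-p&c_p&1
\end{array}
\]
The six ways to select two ends are as follows.
\[
\begin{array}{c|c|c|c|c}
\text{bits in}\to\text{bits out}&\text{selected ends}&\text{product of weights}&\text{squared determinant}&\text{entry of }T_p\\ \hline
00\to00&a,b&c_p&1&1\\
11\to11&a',b'&c_p&1&1\\
10\to10&b,a'&(1-p)c_p&1&1-p\\
01\to01&a,b'&p&(1-p)^2&1-p\\
10\to01&b,b'&1-p&p^2&p\\
01\to10&a,a'&p\,c_p&1&p
\end{array}
\]
In every row, the product of the weights and the squared determinant is $c_p$ times the entry of $T_p$.

\emph{Step 3: gluing.}
The direct sum of the spaces of all nodes has dimension $2|E|+2g=m$. Let $\lambda_{i,b}$ and $\xi_{i,b}\in\mathbb Q^m$ be the weight and vector of the end of wire $i$ that is selected when $z_i=b$. Let $C$ be the product of $c_p$ over all gates. We claim that for every $z$,
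\begin{align}\label{eq:det-val}
\Big(\prod_{i=1}^m\lambda_{i,z_i}\Big)\det(\xi_{1,z_1},\dots,\xi_{m,z_m})^2=C\,\mathrm{val}(z)\,.
\end{align}
If every node has as many selected ends as its dimension, then up to sign the determinant factors over the nodes, and~\eqref{eq:det-val} follows from Step 2. Otherwise, since exactly $m$ ends are selected, some node has more selected ends than its dimension. Both sides then vanish.

For each constraint $z_i=b$ imposed by $\tau$, reset $\lambda_{i,1-b}$ to zero. Finally, set
\[
A_i=\lambda_{i,0}\,\xi_{i,0}\xi_{i,0}^T+\lambda_{i,1}\,\xi_{i,1}\xi_{i,1}^T\,.
\]
By the Cauchy--Binet formula, the coefficient of $t_1\cdots t_m$ in $\det(\sum_it_iA_i)$ is the sum over $z$ of the left-hand side of~\eqref{eq:det-val}, with the reset weights. This sum is $C\,Z(\tau)$.
\end{proof}

We write $a=e^{\pm\gamma}b$ to mean $e^{-\gamma}b\le a\le e^{\gamma}b$. Note that this forces $a=0$ when $b=0$.

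\begin{corollary}\label{cor:seed}
Let $\gamma,\delta\in(0,1)$. There is a deterministic algorithm which takes $G$, $\tau$ and a seed $\omega$, runs in time polynomial in $n$, $1/\gamma$ and $\log(1/\delta)$, and returns a rational $\hat Z(\tau)\ge0$ with the following property. With probability at least $1-\delta$ over a uniformly random seed,
\begin{align}\label{eq:good}
\hat Z(\tau)=e^{\pm\gamma}Z(\tau)\qquad\text{simultaneously for all $\tau$ of length at most $2n$.}
\end{align}
\end{corollary}

\begin{proof}
Combine Proposition~\ref{prop:disc} with Theorem~\ref{thm:chen-liu}. Taking the median of $O(n+\log(1/\delta))$ runs lowers the failure probability for a given $\tau$ to $2^{-2n-1}\delta$. Use the same random bits $\omega$ for every $\tau$, and take a union bound over the fewer than $2^{2n+1}$ strings.
\end{proof}

Call a seed \emph{good} if~\eqref{eq:good} holds. For a fixed seed and a bit $b$, let
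\[
\hat p(b\mid\tau)=\frac{\hat Z(\tau b)}{\hat Z(\tau0)+\hat Z(\tau1)}\,,
\]
with the value $1/2$ when the denominator vanishes. Define the probability distributions
\[
q(x)=\prod_{i=1}^n\hat p(x_i\mid x_1\cdots x_{i-1})\,,\qquad r(y\mid x)=\prod_{i=1}^n\hat p(y_i\mid xy_1\cdots y_{i-1})\,.
\]
Given the seed, these are rational numbers that can be computed exactly in polynomial time.

\begin{lemma}\label{lem:proposal}
If the seed is good, then for every $x$, and for every $y$ when $\Psi(x)>0$,
\[
q(x)=e^{\pm2n\gamma}\,\frac{\Psi(x)^2}{\|\Psi\|^2}\,,\qquad r(y\mid x)=e^{\pm2n\gamma}\,\frac{w(x,y)}{\Psi(x)}\,.
\]
\end{lemma}

\begin{proof}
We have $Z(\tau)=Z(\tau0)+Z(\tau1)$, so $\hat p(b\mid\tau)=e^{\pm2\gamma}Z(\tau b)/Z(\tau)$ whenever $Z(\tau)>0$. If $Z$ is positive on all the prefixes involved, the products telescope, and~\eqref{eq:Z-values} gives the claim. Otherwise the first prefix on which $Z$ vanishes contributes a zero factor, and both sides are zero.
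\end{proof}

\subsection{Cancelling the counting errors}\label{sec:circuit}
Take $\gamma=1/(8n)$ and fix a good seed. Define the importance weight
\begin{align}\label{eq:h}
h(x,y)=\frac{w(x,y)}{2\,r(y\mid x)\sqrt{q(x)\,\hat Z(\emptyset)}}\quad\text{if }w(x,y)>0\,,\qquad h(x,y)=0\quad\text{otherwise.}
\end{align}
When $w(x,y)>0$, Lemma~\ref{lem:proposal} shows that the denominator is positive and that
\[
h(x,y)\le\tfrac12\,e^{(3n+1/2)\gamma}\le\tfrac12\,e^{1/2}<1\,.
\]

By a \emph{computed rotation} we mean a real rotation of one qubit through an angle $\theta\in[0,\pi/2]$, where $\cos^2\theta$ is a rational function value computable in deterministic polynomial time from the basis state of the other qubits. Consider the following circuit on two $n$-qubit registers and a flag qubit, all initialized to zero.
\begin{enumerate}[(i)]
\item For $i=1,\dots,n$, rotate qubit $i$ of the first register with $\cos^2\theta=\hat p(0\mid x_1\cdots x_{i-1})$. As in~\cite{GR}, this produces $\sum_x\sqrt{q(x)}\,\ket x$.
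\item For $i=1,\dots,n$, rotate qubit $i$ of the second register with $\cos^2\theta=\hat p(0\mid xy_1\cdots y_{i-1})$. This is a unitary $U=\sum_x\ket x\bra x\otimes U_x$ with $U_x\ket{0^n}=\sum_y\sqrt{r(y\mid x)}\,\ket y$.
\item Rotate the flag with $\cos^2\theta=h(x,y)^2$.
\item Apply $U^*$, and measure the second register and the flag. Declare success if all outcomes are zero.
\end{enumerate}
The circuit consists of $3n+1$ computed rotations.

\begin{lemma}\label{lem:exact}
For a good seed, the circuit succeeds with probability at least $1/5$. On success, the first register is exactly $\Psi/\|\Psi\|$.
\end{lemma}

\begin{proof}
After step (iii), the component of the state with flag zero is
\[
\sum_{x,y}\sqrt{q(x)\,r(y\mid x)}\;h(x,y)\,\ket x\ket y\,.
\]
Since $\bra{0^n}U_x^*\ket y=\sqrt{r(y\mid x)}$, the component selected by success is
\[
\sum_x\sqrt{q(x)}\sum_yr(y\mid x)\,h(x,y)\,\ket x=\frac1{2\sqrt{\hat Z(\emptyset)}}\sum_x\sum_yw(x,y)\,\ket x=\frac{\Psi}{2\sqrt{\hat Z(\emptyset)}}\,,
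\]
by~\eqref{eq:h} and~\eqref{eq:w}. Its squared norm is $Z(\emptyset)/(4\hat Z(\emptyset))\ge e^{-1/8}/4>1/5$.
\end{proof}

\begin{proof}[Proof of item (1) of Theorem~\ref{thm:quantum}]
Draw a seed as in Corollary~\ref{cor:seed}, with $\gamma=1/(8n)$ and $\delta=\epsilon/3$. So that the circuit is defined for every seed, replace $h$ by zero wherever~\eqref{eq:h} is undefined or exceeds one. Run the circuit $R=\lceil5\log(3/\epsilon)\rceil$ times. Apply $D$ to the first register of the first successful run and output it. If no run succeeds, output $\ket{0^n}$.

The seed is bad with probability at most $\epsilon/3$. For a good seed, all runs fail with probability at most $(4/5)^R\le\epsilon/3$. In the remaining case the output is exactly $\psi_G$, by Lemma~\ref{lem:exact} and~\eqref{eq:signs}. With ideal rotations, the accuracy is therefore $2\epsilon/3$.

To implement a computed rotation to operator-norm error $\zeta$, compute $O(\log(1/\zeta))$ binary digits of $\theta$ reversibly, apply one controlled rotation for each digit, and uncompute the digits. By the Solovay--Kitaev theorem~\cite{NC}, this takes time polynomial in $n$, $\log(1/\epsilon)$ and $\log(1/\zeta)$ over our gate set. Taking $\zeta=\epsilon/(3R(3n+1))$ changes the output by at most $\epsilon/3$ in trace distance.
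\end{proof}

\subsection{Classical sampling and estimation}

\begin{proof}[Proof of item (1) of Theorem~\ref{thm:classical}]
We have $\|\Pi\Phi\|^2=Z(\emptyset)$, so Corollary~\ref{cor:seed} gives the FPRAS.

For the other claims we may assume $\epsilon\le1$. Take $\gamma=\epsilon/(16n)$ and $\delta=\epsilon/8$. The distribution $q$ can be sampled one bit at a time. For a good seed, Lemma~\ref{lem:proposal} shows that its total-variation distance from $|\psi_G|^2$ is at most $1-e^{-2n\gamma}\le2n\gamma=\epsilon/8$. This proves the sampling claim.

Each allowed observable $O$ is block diagonal for a partition of $\bits^n$ into blocks of polynomial size, and the block $B(x)$ containing $x$ is easy to list. For a Pauli string, $B(x)=\{x,x\oplus s\}$, where $s$ marks the flipped qubits. For an operator on $O(\log n)$ qubits, $B(x)$ consists of the strings that agree with $x$ on the other qubits. When $\psi_G(x)\ne0$, let $\phi_x$ be the normalized restriction of $\psi_G$ to $B(x)$. Then
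\[
\langle\psi_G,O\psi_G\rangle=\sum_x|\psi_G(x)|^2\,\langle\phi_x,O\phi_x\rangle\,,\qquad|\langle\phi_x,O\phi_x\rangle|\le1\,.
\]
By~\eqref{eq:signs} and~\eqref{eq:Z-values}, the entry of $\phi_x$ at $x'\in B(x)$ is proportional to $\sqrt{Z(x')}$, with a known sign. Define the unit vector $\hat\phi_x$ in the same way from $\hat Z$. For a good seed, the entries of $\hat\phi_x$ and $\phi_x$ agree up to factors in $[e^{-\gamma},e^\gamma]$. Hence $\|\hat\phi_x-\phi_x\|\le2\gamma$, and the two expectations of $O$ differ by at most $4\gamma$.

Thus, for $x$ drawn from $q$, the variable $\langle\hat\phi_x,O\hat\phi_x\rangle$ lies in $[-1,1]$ and has bias at most $4n\gamma+4\gamma\le\epsilon/2$. By Hoeffding's inequality, the average of $O(\epsilon^{-2})$ independent copies is within $\epsilon/4$ of its mean with probability at least $7/8$. We compute this average to precision $\epsilon/4$. Since the seed is good with probability at least $7/8$, the claim follows.
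\end{proof}

\section{Hardness on general graphs of bounded degree}\label{sec:hardness}

In this section we prove item (2) of Theorems~\ref{thm:quantum} and~\ref{thm:classical}. For a graph $X$, define the rank-three max-cut value
\[
\MC(X)=\max_{\sigma\in(\Sph)^{V(X)}}\sum_{uv\in E(X)}\frac{1-\sigma_u\cdot\sigma_v}2\,.
\]

\begin{theorem}[\cite{Piddock}]\label{thm:piddock}
There are $\Delta_0<\infty$ and $\eta\in(0,1)$ such that it is $\mathsf{NP}$-hard to approximate $\MC(X)$ to within $\eta|E(X)|$ on unweighted graphs $X$ of maximum degree at most $\Delta_0$.
\end{theorem}

This is the reduction of~\cite[Theorem 3 and Lemma 1]{Piddock}, applied twice to bounded-degree max-cut. That reduction is unweighted and keeps the degrees bounded. We also need an elementary low-temperature bound, whose proof is deferred to Appendix~\ref{ap:laplace}.

\begin{lemma}\label{lem:laplace}
For all $K,\delta>0$ there is $\beta_0<\infty$ with the following property. Let $N\ge1$, and let $F:(\Sph)^N\to\mathbb R$ satisfy $|F(\sigma)-F(\sigma')|\le KN\max_v|\sigma_v-\sigma'_v|$. If $\beta\ge\beta_0$, then the probability measure $\nu\propto e^{-\beta F}d\sigma$ satisfies
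\[
\nu\big(F>\min F+\delta N\big)\le e^{-N}\,.
\]
\end{lemma}

\begin{proof}[Proof of item (2) of Theorem~\ref{thm:classical}]
Let $X$ be as in Theorem~\ref{thm:piddock}, with $N$ vertices and $L$ edges. We may assume that $X$ has no isolated vertices, so that $N\le2L\le\Delta_0N$, and that $e^{-N}\le\eta/8$. Put
\[
J(\sigma)=\sum_{uv\in E(X)}\sigma_u\cdot\sigma_v\,,\qquad\text{so that}\qquad\MC(X)=\frac{L-\min J}2\,.
\]
Fix an odd $\ell\ge3$ with $\kappa:=3^{1-\ell}\le\eta/8$. Let $G$ be obtained from $X$ by replacing each edge with $k$ internally disjoint paths of length $\ell$, where the constant $k$ is chosen below. By Lemmas~\ref{lem:classical} and~\ref{lem:path}, the marginal of $\mu_G$ on the vertices of $X$ has density proportional to
\[
\prod_{uv\in E(X)}(1-\kappa\,\sigma_u\cdot\sigma_v)^k=e^{-k\kappa F(\sigma)}\,,\qquad F(\sigma):=-\frac1\kappa\sum_{uv\in E(X)}\log(1-\kappa\,\sigma_u\cdot\sigma_v)\,.
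\]
Since $|\log(1-t)+t|\le t^2$ for $|t|\le1/2$, we have $|F-J|\le\kappa L$. Each term of $F$ is $2$-Lipschitz as a function of $\sigma_u\cdot\sigma_v$, so $F$ satisfies the hypothesis of Lemma~\ref{lem:laplace} with $K=2\Delta_0$. Apply that lemma with $\delta=\eta/8$, and fix an integer $k\ge\max\{2,\beta_0/\kappa\}$. Then $G$ is simple, and its degrees are at most the constant $\Delta=k\Delta_0$.

Outside an event of probability at most $e^{-N}$, we have $J\le\min J+2\kappa L+\delta N$. We always have $J\le\min J+2L$. Therefore
\[
0\le\mu_G(J)-\min J\le\big(2\kappa+2\delta+2e^{-N}\big)L\le\tfrac34\eta L\,.
\]
By Lemma~\ref{lem:classical}, an estimate of $\langle\psi_G,\mathbf S_u\cdot\mathbf S_v\,\psi_G\rangle$ to within $\eta$ gives an estimate of $\mu_G(\sigma_u\cdot\sigma_v)$ to within $\eta$. Summing over $uv\in E(X)$ determines $\min J$ to within $2\eta L$, and hence $\MC(X)$ to within $\eta L$.
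\end{proof}

\begin{proof}[Proof of item (2) of Theorem~\ref{thm:quantum}]
With $G$ and $\Delta$ as above, $\|\mathbf S_u\cdot\mathbf S_v\|\le3(\Delta/2)^2\le\Delta^2$. Let $\epsilon_0=\eta/(4\Delta^2)$. A preparation of accuracy $\epsilon_0$ changes the expectation of $\mathbf S_u\cdot\mathbf S_v$ by at most $2\epsilon_0\Delta^2=\eta/2$. This observable acts on a bounded number of qubits. For each $uv\in E(X)$, measure it on $O(\log N)$ independently prepared copies. With probability at least $2/3$, all the resulting averages are within $\eta$ of their values in $\psi_G$. By the previous proof, this solves an $\mathsf{NP}$-hard problem in quantum polynomial time.
\end{proof}

\section{An exponentially small spectral gap}\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. We first bound $\Gap(G)$ by a classical Dirichlet form, and then build a graph for which $\mu_G$ has a bottleneck. The connection between frustration in $\mu_G$ and the properties of the quantum model was explored heuristically by Laumann, Parameswaran, Sondhi and Zamponi~\cite{LPSZ}, who predicted spin glass order on random graphs.

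\subsection{From classical test functions to quantum states}
Let $G$ be simple. For an edge $e$, let $\mathbb E_e$ denote conditional expectation under $\mu_G$ given all spins except those at the two endpoints of $e$. For a bounded real function $f$, set
\[
\mathcal E(f)=\sum_{e\in E}\mu_G\big((f-\mathbb E_ef)^2\big)\,.
\]

\begin{lemma}\label{lem:test}
If $\mu_G(f)=0$, $\mu_G(f^2)=1$ and $\mathcal E(f)\le1/4$, then $\Gap(G)\le2\,\mathcal E(f)$.
\end{lemma}

\begin{proof}
Let $s=W\psi_G$, so that $\mu_G=|s|^2d\sigma$, and define $\phi=W^*(fs)$. Then $\langle\psi_G,\phi\rangle=\mu_G(f)=0$.

We first bound the energy. The function $\mathbb E_ef$ does not depend on the spins at the endpoints of $e$. By~\eqref{eq:coherent}, the operator $W^*(\mathbb E_ef)W$ acts as the identity on these two tensor factors, and so commutes with $P_e$. Since $P_e\psi_G=0$, it follows that
\[
P_e\phi=P_eW^*\big((f-\mathbb E_ef)s\big)\,.
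\]
Taking squared norms and summing over $e$ gives $\langle\phi,H_G\phi\rangle\le\mathcal E(f)$.

We next bound the norm from below. The operators $Q_v=W_vW_v^*$ are commuting orthogonal projections on $L^2((\Sph)^V)$ with product $WW^*$. Hence $I-WW^*\le\sum_v(I-Q_v)$. For each $v$, choose an edge $e(v)$ containing $v$. Multiplication by $\mathbb E_{e(v)}f$ commutes with $Q_v$, and $Q_vs=s$. Therefore
\[
\|(I-Q_v)(fs)\|\le\big\|(f-\mathbb E_{e(v)}f)s\big\|\,.
\]
Each edge is chosen at most twice, so
\[
\|\phi\|^2=\langle fs,WW^*(fs)\rangle\ge1-2\,\mathcal E(f)\ge\tfrac12\,.
\]
The variational principle now gives the claim.
\end{proof}

\subsection{A bottleneck between the two orientations of a frame}
Let $X$ be a $3$-regular graph on $N$ vertices taken from an expander family. Thus there is $\lambda>0$, independent of $N$, such that for all vectors $(a_v)_{v\in V(X)}$ in $\mathbb R^3$,
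\begin{align}\label{eq:expander}
\sum_{uv\in E(X)}|a_u-a_v|^2\ge\lambda\sum_v|a_v-\bar a|^2\,,\qquad\text{where}\quad\bar a=\frac1N\sum_va_v\,.
\end{align}
Take three copies of $V(X)$, and denote their spins by $a_v$, $b_v$ and $c_v$. Given an integer $k$, form $G$ by adding internally disjoint paths as follows.
\begin{itemize}
\item For each $uv\in E(X)$ and each of the three copies, join $u$ and $v$ in that copy by $k$ paths of length two.
\item For each $v\in V(X)$, join each pair of its three copies by $k$ paths of length two and $3k$ paths of length three.
\end{itemize}
For fixed $k$, the graph $G$ is simple and connected, has bounded degree, and has $O(N)$ vertices and edges. Define $\chi=\det(\bar a,\bar b,\bar c)$.

\begin{lemma}\label{lem:bottleneck}
There is $k$, depending only on $\lambda$, such that $\mu_G(|\chi|<1/2)\le e^{-N}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:path}, the marginal of $\mu_G$ on the three copies has density proportional to $e^{-kF}$, where
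\begin{align*}
F={}&\sum_{uv\in E(X)}\big[g_1(a_u\cdot a_v)+g_1(b_u\cdot b_v)+g_1(c_u\cdot c_v)\big]\\
&+\sum_{v\in V(X)}\big[g_2(a_v\cdot b_v)+g_2(b_v\cdot c_v)+g_2(c_v\cdot a_v)\big]\,,
\end{align*}
with
\[
g_1(t)=\log\frac4{3+t}\,,\qquad g_2(t)=-\log\Big(1+\frac t3\Big)-3\log\Big(1-\frac t9\Big)\,.
\]
On $[-1,1]$ we have $g_1(1)=0$ and $g_1'\le-1/4$, so $g_1(a_u\cdot a_v)\ge|a_u-a_v|^2/8$. We also have $g_2(0)=g_2'(0)=0$ and $g_2''\ge1/16$, so $g_2(t)\ge t^2/32$. In particular $\min F=0$, attained when $(a_v,b_v,c_v)$ is the same orthonormal frame at every $v$.

Suppose that $F\le\delta N$. By~\eqref{eq:expander},
\[
\frac1N\sum_v|a_v-\bar a|^2\le\frac{8\delta}\lambda\qquad\text{and}\qquad\frac1N\sum_v(a_v\cdot b_v)^2\le32\delta\,,
\]
and likewise for the other copies and pairs. Now use the identities
\[
|\bar a|^2=1-\frac1N\sum_v|a_v-\bar a|^2\,,\qquad\bar a\cdot\bar b=\frac1N\sum_va_v\cdot b_v-\frac1N\sum_v(a_v-\bar a)\cdot(b_v-\bar b)\,.
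\]
By Cauchy--Schwarz, every entry of the Gram matrix of $\bar a,\bar b,\bar c$ is within $\sqrt{32\delta}+8\delta/\lambda$ of the corresponding entry of the identity. The determinant of this matrix is $\chi^2$. We may therefore fix $\delta=\delta(\lambda)>0$ so that $F\le\delta N$ implies $|\chi|\ge1/2$.

Finally, $F$ is a function of $3N$ spins, and is a sum of $O(N)$ uniformly Lipschitz terms. Lemma~\ref{lem:laplace}, applied with $\delta/3$ in place of $\delta$, gives $\mu_G(F>\delta N)\le e^{-3N}$ for a large enough constant $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $k$ from Lemma~\ref{lem:bottleneck}, and let $f=\operatorname{sign}\chi$. The measure $\mu_G$ is invariant under $\sigma\mapsto-\sigma$, while $\chi$ is odd and almost surely nonzero. Hence $\mu_G(f)=0$ and $\mu_G(f^2)=1$.

Fix an edge $e$. Let $\sigma\sim\mu_G$, and obtain $\sigma'$ by resampling the two spins of $e$ from their conditional law. Changing one spin moves at most one of $\bar a,\bar b,\bar c$, and moves it by at most $2/N$. These three vectors have length at most one, so $|\chi(\sigma)-\chi(\sigma')|\le4/N$. For $N>8$ it follows that
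\[
\mu_G\big((f-\mathbb E_ef)^2\big)=2\,\mathbb P\big(f(\sigma)\ne f(\sigma')\big)\le2\,\mu_G\big(|\chi|\le4/N\big)\le2e^{-N}\,.
\]
Thus $\mathcal E(f)\le2|E|e^{-N}$. For large $N$, Lemma~\ref{lem:test} gives $\Gap(G)\le4|E|e^{-N}$. Since $|V|$ and $|E|$ are $O(N)$, this is at most $e^{-c|V|}$ for a constant $c>0$.
\end{proof}

\appendix

\section{Deferred low-temperature estimate}\label{ap:laplace}

\begin{proof}[Proof of Lemma~\ref{lem:laplace}]
Let $\sigma^*$ minimize $F$, and put $t=\min\{1,\delta/(2K)\}$. A spherical cap of Euclidean radius $t$ has uniform measure $t^2/4$. The set where $\max_v|\sigma_v-\sigma_v^*|\le t$ therefore has measure $(t^2/4)^N$, and on this set $F\le\min F+\delta N/2$. Restricting the partition function to this set gives
\[
\nu\big(F>\min F+\delta N\big)\le\frac{e^{-\beta(\min F+\delta N)}}{(t^2/4)^N\,e^{-\beta(\min F+\delta N/2)}}=\Big(\frac4{t^2}\,e^{-\beta\delta/2}\Big)^N\,.
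\]
It suffices to take $\beta_0=\frac2\delta\big(1+\log(4/t^2)\big)$.
\end{proof}

\end{document}
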